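# Serre's question on thin sets in degree three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a number field and $f:Y\to\mathbb P^m$ a cover of degree three. We prove that $f(Y(K))$ contains $O_f(B^m)$ points of height at most $B$. This answers Serre's question on thin sets for cubic covers, and leaves only double covers open. The same proof gives uniform dimension growth for cubic varieties with no factor $B^\varepsilon$. In both settings we save a power of $B$ outside the linear spaces of codimension one. The main tool is a theorem that covers an arbitrary set of rational points by few varieties of bounded degree in each codimension.

## 1. Introduction

Let $K$ be a number field and $H$ the multiplicative height on $\mathbb P^n(K)$ relative to $K$. For a subset $A$ of projective space, let $A(B)$ be the set of its $K$-points of height at most $B$. Thus $\#\mathbb P^m(B)\asymp B^{m+1}$.

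Serre [Se, p. 178] asked whether every thin set $M\subset\mathbb P^m(K)$ satisfies
$$\#M(B)\ll_M B^m(\log B)^{O_M(1)}.\tag{1}$$
The essential case is $M=f(Y(K))$, where $f:Y\to\mathbb P^m$ is a *cover* of degree $d\ge2$. By this we mean a dominant, generically finite morphism from an integral $K$-variety. Serre asked the same question for the rational points of an $m$-dimensional projective variety of degree $d\geq2$. This is the dimension growth problem. See [BPW2] for a survey.

### Previous results

For covers, the large sieve of Cohen and Serre gives the exponent $m+\frac12$. The case $m=1$ is classical, and Broberg [Br] treated $m=2$, $d\ge3$ over $\mathbb Q$. Heath-Brown and Pierce [HP] treated smooth cyclic covers in many variables. Under non-degeneracy hypotheses, Bonolis, Pierce and Woo [BPW1] obtained an exponent whose excess over $m$ tends to zero as $m\to\infty$.

The best general result is due to Buggenhout, Cluckers, Salberger, Santens and Vermeulen [BCSSV]. They prove (1) for $d\ge4$. For $d=2,3$ they obtain $B^{m-1+2/\sqrt d}(\log B)^{O(1)}$, so their exponent for cubic covers is $m+0.1547\ldots$.

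For varieties, the uniform bound is $O(B^m)$ when $d\geq5$ and $O(B^m(\log B)^{O(1)})$ when $d=4$; see [Sa2, CCDN, BCK]. For $d=3$ and $K=\mathbb Q$, Salberger proved the bound $O_{X,\varepsilon}(B^{m+\varepsilon})$ in [Sa2] and the uniform bound $O(B^{m+1/7+\varepsilon})$ in [Sa1]. A recent preprint of Huang and Liu [HL] gives the uniform bound $O(B^{m+\varepsilon})$ over number fields, and $O(B^2)$ for cubic surfaces. For general cubics of dimension $m\geq3$, none of these bounds has the form (1).

### New results

Put
$$\theta(m,d)=\Big(1+\frac1m\Big)d^{-1/m}.$$
The sequence $(1+1/m)^m$ increases to $e<3$. Hence $\theta(m,d)<1$ for $d\ge3$, and $\theta(m,3)$ increases with $m$.

**Theorem 1.** *Let $m\ge1$ and let $f:Y\to\mathbb P^m$ be a cover of degree $3$ over $K$. Then $f(Y(K))$ contains $O_f(B^m)$ points of height at most $B$.*

There is no hypothesis on singularities or on the Galois group. The theorem follows from a more precise statement.

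**Theorem 2.** *Let $m,w\ge1$. Let $F=y^3+f_1(x)y^2+f_2(x)y+f_3(x)$ be irreducible over $K$, where $f_i\in\mathcal O_K[x_0,\dots,x_m]$ is a form of degree $wi$. Let $\Omega$ be the set of $x\in\mathbb P^m(K)$ for which $F(y,x)$ has a root in $K$. Then*
$$\#\Omega(B)\ll_{K,F} B^m.$$
*All but $O_{K,F,\varepsilon}(B^{m-1+\theta(m,3)+\varepsilon})$ points of $\Omega(B)$ lie on $K$-hyperplanes all of whose $K$-points belong to $\Omega$.*

The example $F=y^3-x_0x_1x_2$ shows that the bound $B^m$ is optimal for $m\geq2$.

**Theorem 3.** *Let $X\subset\mathbb P^n$ be a geometrically irreducible variety over $K$, of dimension $m\geq1$ and degree $d\ge3$. Then*
$$\#X(B)\ll_{K,n,d}B^m.$$
*All but $O_{K,n,d,\varepsilon}(B^{m-1+\theta(m,d)+\varepsilon})$ points of $X(B)$ lie on $(m-1)$-dimensional $K$-linear subspaces of $X$.*

The main new case of Theorem 3 is $d=3$, $m\ge3$. There it removes the $\varepsilon$ from [Sa2] and [HL], and it adds a power saving.

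**Corollary 4.** *The bound (1) holds for every thin set contained in a finite union of proper subvarieties and images of covers of degree at least $3$. In particular, for a Galois cover of $\mathbb P^m$ with group $G$, the specialized Galois group has index at most $2$ in $G$ at all but $O(B^m(\log B)^{O(1)})$ points of $\mathbb P^m(B)$.*

We do not settle the case of double covers. Our method needs $\theta(m,d)<1$, whereas $\theta(m,2)>1$ for $m\ge2$.

### Method

Our starting point is Vermeulen's treatment of lines on affine surfaces [V, §4], which refines [BHS, Proposition 1]. Once the determinant method has confined the points to few subvarieties, the difficulty lies in the linear ones. Vermeulen weights each line by the reciprocal of the height of its direction. He then controls the sum of these weights by applying the determinant method again, at the scale of that height.

We carry out this idea for linear spaces of every dimension (§7). This lets us avoid slicing down to affine surfaces, which is the source of the exponent $2/\sqrt3$. It requires a determinant method that works in all codimensions at once, and Theorem 8 provides one.

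The proof of Theorem 8 uses two ideas from elsewhere. The first is the use of several primes to handle points of high multiplicity, due to Binyamini, Cluckers and Kato [BCK]. The second is the Hilbert function bound of Chardin and Philippon [CP], applied in the spirit of Walsh [W].

## 2. Preliminaries

Let $\kappa=[K:\mathbb Q]$ and $\mathcal O=\mathcal O_K$, and fix an embedding $K\subset\mathbb C$. All implied constants may depend on $K$ and on the ambient dimension $n$. In §§2–7, a *variety* is an irreducible closed subvariety of $\mathbb P^n_{\mathbb C}$.

For $x\in\mathcal O^N$ put $\|x\|=\max_{i,\sigma}|\sigma x_i|^\kappa$, where $\sigma$ runs over the complex embeddings of $K$. We use the following standard facts (cf. [Se, Ch. 13]).

* A nonzero $x\in\mathcal O^{n+1}$ satisfies $H(x)\le\|x\|$.
* Every point of $\mathbb P^n(K)$ has a representative $x\in\mathcal O^{n+1}$ with $\|x\|\ll H(x)$ whose coordinates generate an ideal of norm $O(1)$. We fix such representatives and evaluate forms at them.
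* (*Trivial bound.*) An affine algebraic set of dimension at most $k$ and total degree $\delta$ contains $O(\delta B^k)$ points $x\in\mathcal O^N$ with $\|x\|\le B$.

Let $h_Z(t)$ be the dimension of the space of forms of degree $t$ modulo those vanishing on $Z$.

**Definition.** A set $S\subset\mathbb P^n(K)$ is *$D$-dense* in a variety $Z$ if every form of degree at most $D$ that vanishes on $S\cap Z$ vanishes on $Z$.

For an integer $D$, this says that the matrix of values of the monomials of degree $D$ on $S\cap Z$ has rank $h_Z(D)$. The forms vanishing on $S\cap Z$ are spanned by forms over $K$. Also, $Z$ is the zero set of a collection of forms of degree $\deg Z$. So if $S$ is $D$-dense in $Z$ and $D\ge\deg Z$, then $Z$ is defined over $K$.

**Lemma 5.** *Let $Z$ be a variety of dimension $k\ge1$ and degree $\delta$, and let $t\geq1$ be an integer.*

1. *We have $h_Z(t)\le(n+1)\delta t^k$.*
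2. *If $t<\delta$, then $h_Z(t)\ge t^{k+1}/(k+1)!$.*
3. *Suppose that $Z$ is an irreducible component of the zero set $Y$ of a collection of forms of degree $D_0\geq1$. If $t\ge2nD_0$, then $h_Z(t)\ge\delta t^k/(2^nn!)$.*

*Proof.* (1) The $t$-th Veronese image of $Z$ has degree $\delta t^k$ and spans a projective space of dimension $h_Z(t)-1$. Its degree exceeds its codimension in that space. So $h_Z(t)\le\delta t^k+k$.

(2) A general projection maps $Z$ onto a hypersurface of degree $\delta$ in $\mathbb P^{k+1}$. Hence $h_Z(t)\ge\binom{t+k+1}{k+1}$.

(3) This is a form of the bound in [CP]; we include a proof. The case $k=n$ is clear, so let $r=n-k\ge1$. In general coordinates, $(x_0:\dots:x_k)$ defines a finite map $Z\to\mathbb P^k$ of degree $\delta$. Choose a general point $u=(1:u_1:\dots:u_k)$. Near $u$ the map is a covering with $\delta$ sheets, and its fibre $\{a_1,\dots,a_\delta\}$ over $u$ meets no other component of $Y$.

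The $a_l$ are therefore isolated points of $Y\cap A$, where $A\cong\mathbb C^r$ is given by $x_0=1$ and $x_i=u_i$ for $1\le i\le k$. Take $r$ general linear combinations $g_1,\dots,g_r$ of the defining forms, restricted to $A$. They have only finitely many common zeros outside $Y\cap A$. So each $a_l$ is an isolated common zero.

For $x,z\in A$ write
$$g_i(x)-g_i(z)=\sum_jg_{ij}(x,z)(x_j-z_j),\qquad\Gamma(x,z)=\det(g_{ij}),$$
with $\deg g_{ij}<D_0$. Let $R_l$ be the local ring of $\mathbb C[z]/(g_1,\dots,g_r)$ at $a_l$. By Wiebe's lemma [BH, §2.3], $\Gamma(a_l,z)$ generates the socle of the Artinian complete intersection $R_l$. In particular it is nonzero in $R_l$. For $l'\ne l$, Cramer's rule shows that $\Gamma(a_{l'},z)$ annihilates every $z_j-a_{l',j}$ in $R_l$. One of these elements is a unit, so $\Gamma(a_{l'},z)=0$ in $R_l$.

Choose a linear functional on $R_l$ taking the value $1$ at $\Gamma(a_l,z)$. Apply it to the coefficients of $\Gamma(x,z)$, viewed as a polynomial in $x$, and homogenize. This gives forms $P_l$ of degree $nD_0$ with $P_l(a_l)=1$ and $P_l(a_{l'})=0$ for $l'\neq l$.

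Suppose that $\sum_l q_l(x_0,\dots,x_k)P_l$ vanishes on $Z$, where the $q_l$ are forms of degree $t-nD_0$. The matrix of values of the $P_l$ on the $\delta$ sheets is invertible near $u$. So each $q_l$ vanishes near $u$, and is zero. Thus
$$h_Z(t)\ge\delta\binom{t-nD_0+k}{k}\ge\frac{\delta(t/2)^k}{k!}.\qquad\square$$

We also need a standard projection lemma (cf. [BHS, §3]).

**Lemma 6.** *Let $Z$ be a variety defined over $K$, of dimension $k\ge1$ and degree $\delta\ge2$. There are linear forms $y,u_0,\dots,u_k$ with integer coefficients of size $O_\delta(1)$ such that:*

* *the $u_i$ have no common zero on $Z$;*
* *$(y:u)$ maps $Z$ onto a hypersurface $F(y,u)=0$ of degree $\delta$, where $F\in K[y,u]$ is absolutely irreducible and $y^\delta$ has coefficient $1$;*
* *the fibres of this map have at most $\delta$ points.*

*Proof.* Let $\mathrm{Ch}$ be the Chow form of $Z$, and consider $\mathrm{Ch}(Tu_0-y,u_1,\dots,u_k)$ as a polynomial in $T$. Its leading coefficient is $\mathrm{Ch}(u_0,\dots,u_k)$. For general linear forms it has $\delta$ distinct roots. So the product of its leading coefficient and its discriminant is a nonzero polynomial of degree $O_\delta(1)$ in the coefficients of the linear forms. Choose integers of size $O_\delta(1)$ at which this product is nonzero.

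Then the $u_i$ have no common zero on $Z$. The map is therefore finite, and its fibres have at most $\delta$ points by Bézout's theorem. Its image has degree at most $\delta$, avoids $(1:0:\dots:0)$, and meets the line $u_1=\dots=u_k=0$ in exactly $\delta$ points. $\square$

## 3. Varieties of large degree

The degree of the auxiliary form in the next result depends only on the degree of the equations of $Z$. This can be far smaller than $\deg Z$.

**Proposition 7.** *Let $0<\eta\le1$. There is a constant $C=C(K,n,\eta)$ with the following property. Let $B\ge C$, and let $Z$ be a variety of dimension $k\ge1$ and degree $\delta>C$. Suppose that $Z$ is a component of the zero set of a collection of forms of degree $D_0\geq 1$. Then $Z(B)$ is not $D_0B^\eta$-dense in $Z$.*

*Proof.* Put
$$\gamma=\frac{\eta}{2n},\qquad P=B^\gamma,\qquad D=2nD_0,\qquad s=h_Z(D),\qquad j=\lceil4D/\gamma\rceil.$$
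Put $A=2^{n+1}(n+1)!\,(6/\gamma)^n$, and fix an integer $t>(n+1)!\,A$ depending only on $n$ and $\eta$. We take $C\ge t$, so that Lemma 5(2) gives
$$h:=h_Z(t)>At^k.\tag{2}$$
Throughout the proof, $B$ is large in terms of $K,n,\eta$.

Let $\mathfrak p$ be a prime ideal with $P\le N\mathfrak p\le2P$. Our representatives are nonzero modulo $\mathfrak p$. For $a\in\mathbb P^n(\mathcal O/\mathfrak p)$, let $S_a$ be the set of points of $Z(B)$ that reduce to $a$. Call $a$ *heavy* if $S_a$ is $D$-dense in $Z$.

*Step 1: one heavy class.* Let $a$ be heavy. The evaluation map $\mathcal O_{\mathfrak p}[x]_D\to\mathcal O_{\mathfrak p}^{S_a}$ has rank $s$. Let $\Delta\in\mathcal O$ be a nonzero $s\times s$ minor in the monomial basis. Since $s\le2^{nD}$,
$$|N_{K/\mathbb Q}\Delta|\le(s!)^\kappa\,(O(B))^{sD}\le B^{2sD}.$$
So $v_{\mathfrak p}(\Delta)\le2sD/\gamma\le js/2$.

The product of the $s$ elementary divisors of the evaluation map divides $\Delta$. Hence at least $s/2$ of them have valuation less than $j$. The Smith normal form now gives at least $s/2$ forms $g_{a,i}\in\mathcal O_{\mathfrak p}[x]_D$ such that, for $c_i\in\mathcal O_{\mathfrak p}$,
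$$\sum_ic_ig_{a,i}\equiv0\pmod{\mathfrak p^j}\ \text{ on }S_a\quad\Longrightarrow\quad\text{all }c_i\equiv0\pmod{\mathfrak p}.\tag{3}$$

*Step 2: the heavy classes impose few conditions in degree $t$.* Let $\rho$ be the rank, over $\mathcal O/\mathfrak p$, of the matrix of values of the monomials of degree $t$ at the heavy classes. Choose heavy classes $a_1,\dots,a_\rho$ and forms $\phi_1,\dots,\phi_\rho\in\mathcal O[x]_t$ such that $\phi_l(a_{l'})\not\equiv0\pmod{\mathfrak p}$ exactly when $l=l'$.

We claim that the forms $\phi_l^{\,j}g_{a_l,i}$, of degree $tj+D$, are linearly independent as functions on $Z(B)$. Otherwise there is a relation with coefficients $c_{l,i}\in\mathcal O_{\mathfrak p}$, one of which is a unit. Fix the corresponding $l$, and evaluate the relation on $S_{a_l}$. There $\phi_l$ takes unit values, and $\phi_{l'}^{\,j}\equiv0\pmod{\mathfrak p^j}$ for $l'\ne l$. This contradicts (3).

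Consequently, by Lemma 5(1),
$$\rho s/2\le h_Z(tj+D)\le(n+1)\,\delta\,(6tD/\gamma)^k.$$
Lemma 5(3) gives $s\ge\delta D^k/(2^nn!)$. Therefore $\rho\le At^k$, and so $\rho<h$ by (2).

*Step 3: several primes.* Put $h_0=\binom{t+n}{n}\geq h$ and $J=\lceil(th_0+1)/\gamma\rceil$. By the prime ideal theorem, we may choose $J$ distinct prime ideals with norms in $[P,2P]$. Let $S'$ be the set of points of $Z(B)$ whose class is heavy for all $J$ of them.

Consider the matrix of values of the monomials of degree $t$ on $S'$. By Step 2, each $h\times h$ minor is divisible by all $J$ primes. Its norm has absolute value $O_\eta(B^{th_0})$, which is less than $P^J$. So all these minors vanish. Hence some form of degree $t$ vanishes on $S'$ but not on $Z$.

Every other point of $Z(B)$ lies in one of at most $2J(2P)^n$ classes that are not heavy. For each such class $a$, choose a form of degree at most $D$ that vanishes on $S_a$ but not on $Z$.

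The product of all the chosen forms vanishes on $Z(B)$. It does not vanish on $Z$, since $Z$ is irreducible. Its degree is at most $t+2J(2P)^nD\le D_0B^\eta$. $\square$

## 4. The covering theorem

**Theorem 8.** *Let $0<\varepsilon\le1$. There is a constant $C=C(K,n,\varepsilon)$ with the following property. Let $X$ be a variety of dimension $m\ge1$ and degree $d$. Let $B\ge C$, $D\ge d$ and $S\subset X(B)$, and put $E=DB^\varepsilon$. Then there is a finite family $\mathcal Z$ of subvarieties of $X$ such that:*

* **(a)** *every subvariety of $X$ in which $S$ is $E$-dense lies in a member of $\mathcal Z$; in particular, $\mathcal Z$ covers $S$;*
* **(b)** *at most $dE^c$ members have codimension $c$ in $X$;*
* **(c)** *$S$ is $D$-dense in every member;*
* **(d)** *every member has degree at most $C$.*

*Proof.* Codimensions are taken in $X$. Put $\beta_i=\varepsilon(2n)^{-i}$ and $\eta=\beta_n/4$, and define
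$$D_i=\lceil EB^{-\beta_i}\rceil,\qquad E_i=EB^{-\beta_i+2\eta}.$$
For $0\le i<m$ we have $\beta_i\ge8\eta$. So for large $B$,
$$D_i\ge D,\qquad D_{i+1}\ge2nD_i,\qquad D_iB^\eta<E_i\le E.\tag{4}$$
For $0\le i<c\le m$ we also have
$$\frac{E_i\cdots E_{c-1}}{D_{i+1}^{\,c-i}}\le B^{-\beta_i+2\eta+n\beta_{i+1}}=B^{-\beta_i/2+2\eta}\le B^{-2\eta}.\tag{5}$$

Give a subvariety $Z$ of codimension $c$ the weight
$$\omega(Z)=\frac{\deg Z}{E_0\cdots E_{c-1}}.$$
The family $\{X\}$ satisfies (a) and has total weight $d$. Only finitely many numbers in $[0,d]$ occur as total weights of finite families. We may therefore choose a finite family $\mathcal Z$ that satisfies (a) and has least total weight. Property (b) follows at once.

Every zero-dimensional member is a point of $S$, since otherwise we could delete it. So (c) and (d) hold for such members. Now let $Z\in\mathcal Z$ have codimension $c<m$.

*Claim 1: $S$ is $D_cB^\eta$-dense in $Z$.*

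Otherwise some form $g$ of degree less than $E_c$ vanishes on $S\cap Z$ but not on $Z$. Replace $Z$ by the components of $Z\cap\{g=0\}$. By Bézout's theorem the total weight decreases. If $V\subset Z$ is a variety in which $S$ is $E$-dense, then $g$ vanishes on $V$, so $V$ lies in one of these components. Thus (a) still holds, which contradicts minimality.

For the second claim, let $Y_i$ be the zero set of all forms of degree $D_i$ that vanish on $Z$. Since $D_0\ge d$, we have $X\supset Y_0\supset Y_1\supset\dots\supset Z$.

*Claim 2: $Z$ is a component of $Y_c$.*

Suppose not. Let $i\ge0$ be least such that there is a variety $W$ of codimension at most $i$ with $Z\subset W\subset Y_{i+1}$. The value $i=c-1$ has this property, so $i<c$.

Then $W$ has codimension exactly $i$ and is a component of $Y_i$. This is clear if $i=0$. If $i\ge1$, it holds because every component of $Y_i$ containing $W$ has codimension at least $i$, by the minimality of $i$.

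Since $Z\subset W\subset Y_{i+1}$, the same forms of degree $D_{i+1}$ vanish on $Z$ and on $W$. By (4) and parts (3) and (1) of Lemma 5,
$$\deg W\cdot D_{i+1}^{\,m-i}\ll h_W(D_{i+1})=h_Z(D_{i+1})\ll\deg Z\cdot D_{i+1}^{\,m-c}.$$
Together with (5), this gives $\omega(W)\ll B^{-2\eta}\omega(Z)$. For large $B$, replacing $Z$ by $W$ lowers the total weight and preserves (a). This is again a contradiction.

Claim 1 gives (c). Claims 1 and 2 together with Proposition 7 give (d). $\square$

## 5. An auxiliary form for a cover

The next proposition is an instance of Salberger's global determinant method [Sa2]. For closely related statements see [BCSSV, §3] and [HL, §3]. We prove the version that we need.

**Proposition 9.** *Fix $k,w\ge1$ and $\delta\ge2$. Let*
$$F=y^\delta+f_1(u)y^{\delta-1}+\dots+f_\delta(u)$$
*be irreducible in $K[y,u_0,\dots,u_k]$, where $f_i$ is a form of degree $wi$. For $B\ge16$ put*
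$$\Sigma=\{(y,u)\in\mathcal O^{k+2}:F(y,u)=0,\ \|u\|\le B,\ \|y\|\le B^w\}.$$
*Then some nonzero form $g(u)$ of degree $\ll B^{\theta(k,\delta)}(\log B)^{O(1)}$ vanishes on $\Sigma$. The constants depend only on $K,k,w,\delta$.*

*Proof.* Give $y$ weight $w$ and each $u_i$ weight $1$. It suffices to find a weighted form $G\in K[y,u]$, satisfying the stated degree bound, that vanishes on $\Sigma$ and is not divisible by $F$. Indeed, $g=\operatorname{Res}_y(F,G)$ is then a nonzero form of degree $\delta\deg G$ that vanishes on $\Sigma$.

*Reductions.* We may assume that $F$ is, up to scalars, the only weighted form of degree $w\delta$ that vanishes on $\Sigma$. By Cramer's rule, a nonzero scalar multiple $qF$ has coefficients in $\mathcal O$ of size $B^{O(1)}$.

Moreover, $F$ is absolutely irreducible. Otherwise each $K$-rational zero of $F$ would lie on all of its conjugate factors, and $u_0^w\,\partial F/\partial y$ would vanish on $\Sigma$.

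By Noether's theorem [Sch, Ch. V, Theorem 2A], the failure of absolute irreducibility in a given degree is detected, over every field, by the vanishing of fixed integer forms in the coefficients. So there is a nonzero multiple $q_0\in\mathcal O$ of $q$, of size $B^{O(1)}$, such that $F$ is absolutely irreducible modulo every $\mathfrak p\nmid q_0$.

Let $R(u)$ be the discriminant of $qF$ with respect to $y$. It is a nonzero form of positive bounded degree. Since we may multiply $G$ by $R$, it suffices to treat the subset $\Sigma'\subset\Sigma$ on which $R(u)\ne0$.

*The determinant.* Let $D\ge w\delta$ be an integer. The number of monomials $y^iu^\alpha$ of weighted degree $D$ with $i<\delta$ is
$$s=\delta D^k/k!+O(D^{k-1}).$$
No nonzero linear combination of them is divisible by $F$. Suppose that no such combination vanishes on $\Sigma'$. Then their values at some $s$ points of $\Sigma'$ form the columns of a nonzero determinant $\Delta\in\mathcal O$, and
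$$\log|N_{K/\mathbb Q}\Delta|\le\kappa s\log s+sD\log B.\tag{6}$$

*A local estimate.* Let $\mathfrak p$ be a prime ideal of norm $Q$. Call one of the $s$ points *good* if $\mathfrak p\nmid q_0R(u)$, and let $b_{\mathfrak p}$ be the number of points that are not good.

A good point has $u\not\equiv0\pmod{\mathfrak p}$. Sort the good points into classes according to their reductions modulo $\mathfrak p$, up to the scaling $(y,u)\mapsto(\lambda^wy,\lambda u)$. By the Lang–Weil estimate there are at most $Q^k(1+O(Q^{-1/2}))$ classes.

Within one class, scale the points by $\mathfrak p$-adic units so that a fixed coordinate $u_\nu$ equals $1$. This does not change $v_{\mathfrak p}(\Delta)$, and it makes the points congruent modulo $\mathfrak p$. Let $z\equiv0\pmod{\mathfrak p}$ be the vector of the other $k$ coordinates of $u$, minus their values at one point of the class.

Since $y$ is a simple root modulo $\mathfrak p$, Hensel's lemma expresses $y$ as a power series in $z$ with $\mathfrak p$-integral coefficients. So every column in the class has the form $\sum_{\alpha\in\mathbb Z_{\geq0}^k}z^\alpha\mathbf v_\alpha$, with $\mathfrak p$-integral vectors $\mathbf v_\alpha$ that depend only on the class.

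Expand $\Delta$ multilinearly. A term vanishes if some $\alpha$ is repeated within a class. List the $\alpha$ by increasing $|\alpha|$. The $l$-th one satisfies $l\le\binom{|\alpha|+k}{k}$, and hence $|\alpha|\ge(k!\,l)^{1/k}-k$. A class with $t$ points therefore contributes at least
$$c_kt^{1+1/k}-kt,\qquad c_k=\frac{k}{k+1}(k!)^{1/k},$$
to $v_{\mathfrak p}(\Delta)$. Now apply Hölder's inequality over the classes, and use $(1-x)^{1+1/k}\ge1-2x$ for $0\le x\le1$. This gives
$$v_{\mathfrak p}(\Delta)\ge c_ks^{1/k}\,\frac{s-2b_{\mathfrak p}}{Q}-O\big(s^{1+1/k}Q^{-3/2}+s\big).\tag{7}$$

*Summing over primes.* We have the standard estimates
$$\sum_{Q\le D}\frac{\log Q}{Q}=\log D+O(1),\qquad\sum_{Q\le D}\log Q\ll D.$$
If $0\neq a\in\mathcal O$ has size $B^{O(1)}$, then $\sum_{\mathfrak p\mid a}(\log Q)/Q\ll\log\log B$, as one sees by splitting the sum at $Q=\log B$. Hence $\sum_{\mathfrak p}b_{\mathfrak p}(\log Q)/Q\ll s\log\log B$.

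Multiply (7) by $\log Q$ and sum over the primes with $Q\le D$. Since $c_ks^{1/k}=D/\theta(k,\delta)+O(1)$, we obtain
$$\log|N_{K/\mathbb Q}\Delta|\ge sD\Big(\frac{\log D}{\theta(k,\delta)}-O(\log\log B)\Big).$$
Comparison with (6) gives $\log D\le\theta(k,\delta)\log B+O(\log\log B)$. For any larger $D$, the required form $G$ exists. $\square$

## 6. Linear spaces and quadrics

Let $L\subset\mathbb P^n$ be a $K$-linear subspace of dimension $k\geq0$, and put $r=k+1$. The vectors of $\mathcal O^{n+1}$ in the cone over $L$ form a lattice $\Lambda$ of rank $r\kappa$ over $\mathbb Z$. Give it the Euclidean norm $|x|^2=\sum_{i,\sigma}|\sigma x_i|^2$, and let $\det L$ be its covolume. Nonzero vectors have length at least $1$, so $\det L\gg1$.

**Lemma 10.**

1. *For $B\geq 1$ we have $\#L(B)\ll B^{k+1}/\det L+B^k$.*
2. *There is $c_0=c_0(K,n)>0$ such that, if $T\ge1/c_0$ and $\det L\le c_0T$, then $L(T)$ is $(T/2)$-dense in $L$.*

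*Proof.* (1) Let $\lambda_1\le\dots\le\lambda_{r\kappa}$ be the successive minima of $\Lambda$. By the geometry of numbers,
$$\#L(B)\ll\prod_i\big(1+B^{1/\kappa}/\lambda_i\big),\qquad\prod_i\lambda_i\asymp\det L.$$
Any $k\kappa+1$ vectors of $\Lambda$ that are independent over $\mathbb Q$ span $K\Lambda$ over $K$. Multiplying them by an integral basis of $\mathcal O$ shows that $\lambda_{r\kappa}\ll\lambda_{k\kappa+1}$.

If $\lambda_{r\kappa}\le B^{1/\kappa}$, the first product is $O(B^r/\det L)$. Otherwise its last $\kappa$ factors are $O(1)$, and the product is $O(B^k)$.

(2) Choose a prime ideal with $T/2<N\mathfrak p\le T$. Let $\ell$ be a line in the $r$-dimensional $\mathcal O/\mathfrak p$-vector space $\Lambda/\mathfrak p\Lambda$. Its preimage in $\Lambda$ has index $(N\mathfrak p)^{r-1}$. By Minkowski's theorem, this preimage contains a vector $x\ne0$ with
$$\|x\|\ll\big((N\mathfrak p)^{r-1}\det L\big)^{1/r}.$$
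If $c_0$ is small, then $\|x\|<N\mathfrak p\le T$. Every nonzero vector of $\mathfrak p\Lambda$ has $\|x\|\ge N\mathfrak p$. So $x$ represents a point of $L(T)$, and its reduction spans $\ell$.

Suppose that a form over $K$ vanishes on $L(T)$ but not on $L$. Write its restriction to $L$ in a basis of the free module $\Lambda\otimes_{\mathcal O}\mathcal O_{\mathfrak p}$, and scale it to be primitive at $\mathfrak p$. Its reduction is a nonzero form that vanishes on all of $(\mathcal O/\mathfrak p)^r$. Its degree is therefore at least $N\mathfrak p>T/2$. $\square$

The next lemma is [HB, Theorem 2] over $\mathbb Q$; see also [HL, Lemma 2.2]. We recall the standard proof.

**Lemma 11.** *A variety $Z$ defined over $K$, of degree $2$ and dimension $k$, satisfies $\#Z(B)\ll_\varepsilon B^{k+\varepsilon}$.*

*Proof.* By Lemma 6, it suffices to count the zeros $z\in\mathcal O^{k+2}$, with $\|z\|\ll B$, of a quadratic form $q$ of rank at least $3$. If a second, independent quadratic form vanishes at all these zeros, the trivial bound gives $O(B^k)$. Otherwise, by Cramer's rule, we may take $q$ to have integral coefficients of size $B^{O(1)}$.

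After a bounded change of variables, $q(z_0,z_1,0,\dots,0)$ is nondegenerate and contains $z_0^2$. Completing squares turns $q=0$ into
$$U^2-bV^2=R(z_2,\dots,z_{k+1}).$$
Here $b\ne0$, $R$ is a nonzero quadratic form, and all coefficients are integral of size $B^{O(1)}$. The linear forms $U,V$ determine $z_0,z_1$ once the other variables are fixed.

There are $O(B^{k-1})$ choices of $(z_2,\dots,z_{k+1})$ with $R=0$, and each gives $O(B)$ zeros. For each of the $O(B^k)$ other choices, a zero is determined by $\alpha=U+V\sqrt b$. This number divides $R$ in the ring of integers of $K(\sqrt b)$. By the divisor bound, the ideal $(\alpha)$ has $O_\varepsilon(B^{\varepsilon/2})$ possible values.

All conjugates of $\alpha$ have absolute value between $B^{-O(1)}$ and $B^{O(1)}$. Only $O(1)$ algebraic integers of degree at most $2\kappa$ have all their conjugates bounded by $2$. A dyadic division of the sizes of the conjugates therefore shows that each ideal has $(\log 2B)^{O(1)}$ such generators. $\square$

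## 7. Counting each linear space at its own scale

Let $X$ be a variety of dimension $m\ge1$ and degree $d$, and let $\Omega$ be a set of $K$-points of $X$. Call a $K$-linear subspace $L\subset X$ *full* if all its $K$-points belong to $\Omega$. Let $\Omega^\circ$ be the set of points of $\Omega$ that lie on no full subspace of dimension $m-1$.

**Proposition 12.** *Let $0<\theta<1$ and $T_0\ge1$. Assume the following.*

* **(H1)** *For $T\ge T_0$, the set $\Omega(T)$ is not $T^\theta$-dense in $X$.*
* **(H2)** *For $T\ge T_0$, every $K$-linear subspace of $X$ in which $\Omega(T)$ is $T^\theta$-dense is full.*
* **(H3)** *Every nonlinear variety $Z\subset\mathbb P^n$ defined over $K$, of dimension $k<m$, satisfies $\#Z(B)\ll_{\deg Z,\varepsilon}B^{k+\varepsilon}$.*

*Then*
$$\#\Omega(B)\ll_{d,\theta,T_0}B^m,\qquad\#\Omega^\circ(B)\ll_{d,\theta,T_0,\varepsilon}B^{m-1+\theta+\varepsilon}.$$

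*Proof.* Take $\varepsilon>0$ so small that $\tau=\theta+\varepsilon<1$. Let $C$ be the constant of Theorem 8. Enlarge $T_0$ so that
$$T_0^\theta\ge\max(C,d),\qquad T_0\ge1/c_0,\qquad T_0^\tau\le T_0/2.$$
Put $T_i=2^iT_0$, and let $I\geq0$ be least with $T_I\ge B$. Then $T_i\ll B$ for $i\le I$.

For $0\le i\le I$, apply Theorem 8 with height bound $T_i$, with $S=\Omega(T_i)$ and with $D=T_i^\theta$. Call the resulting family $\mathcal Z_i$. It has $O(T_i^{c\tau})$ members of codimension $c$. By (c) and (d), its members have bounded degree and are defined over $K$. By (H1) they have positive codimension, and by (H2) the linear ones are full.

Put $\mathcal Z_0^*=\mathcal Z_0$. For $i\ge1$, obtain $\mathcal Z_i^*$ from $\mathcal Z_i$ by deleting the linear members $L$ with $\det L\le c_0T_{i-1}$.

A deleted $L$ is full, so Lemma 10(2) shows that $\Omega(T_{i-1})$ is $T_{i-1}^\tau$-dense in $L$. By Theorem 8(a), $L$ lies in a member of $\mathcal Z_{i-1}$. Since $\mathcal Z_I$ covers $\Omega(B)$, descending induction gives
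$$\Omega(B)\subset\bigcup_{i=0}^I\ \bigcup_{Z\in\mathcal Z_i^*}Z(B).$$

Every linear member $L$ of $\mathcal Z_i^*$ has $\det L\gg T_i$. If its codimension is $c$, then Lemma 10(1) gives
$$\#L(B)\ll B^{m-c+1}/T_i.$$
We can now bound the contribution of $\mathcal Z_i^*$.

* The linear members of codimension $1$ contribute $O(T_i^{\tau-1}B^m)$ points to $\Omega(B)$, and none to $\Omega^\circ(B)$.
* The linear members of codimension $c\ge2$ contribute
$$\ll T_i^{c\tau-1}B^{m-c+1}\le T_i^{\tau+c-2}B^{m-c+1}\ll T_i^\tau B^{m-1}.$$
* By (H3), the nonlinear members of codimension $c\ge1$ contribute
$$\ll T_i^{c\tau}B^{m-c+\varepsilon}\ll T_i^\tau B^{m-1+\varepsilon}.$$

Finally, $\sum_iT_i^{\tau-1}\ll1$ and $\sum_{i\le I}T_i^\tau\ll B^\tau$. Hence
$$\#\Omega^\circ(B)\ll B^{m-1+\theta+2\varepsilon},\qquad\#\Omega(B)\ll B^m+B^{m-1+\theta+2\varepsilon}.$$
Taking $\varepsilon$ small proves both assertions. $\square$

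## 8. Proofs of the main results

**Proof of Theorem 3.** We use induction on $m$. Let $\Omega=X(K)$ and fix $\theta\in(\theta(m,d),1)$. We verify the hypotheses of Proposition 12.

Hypothesis (H2) is automatic. Hypothesis (H3) is vacuous for $m=1$. For $m>1$ it follows from Lemma 11 and the induction hypothesis.

For (H1), take $y,u_0,\dots,u_m$ and $F$ from Lemma 6. Each point of $X(T)$ gives an integral zero $(y,u)$ of $F$ with $\|(y,u)\|\ll_dT$. Proposition 9, with $w=1$, gives a nonzero form $g(u)$ that vanishes on $X(T)$. Its degree is at most $T^\theta$ once $T\ge T_0(K,n,d,\theta)$. Since $u:X\to\mathbb P^m$ is surjective, $g$ does not vanish on $X$.

So Proposition 12 applies, with constants depending only on $K,n,d,\theta,\varepsilon$. As $\theta$ may be arbitrarily close to $\theta(m,d)$, the theorem follows. $\square$

**Proof of Theorem 2.** Take $X=\mathbb P^m$ and fix $\theta\in(\theta(m,3),1)$. Hypothesis (H3) follows from Theorem 3 and Lemma 11.

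Let $L$ be a $K$-linear subspace of dimension $k$. Hypothesis (H2) is trivial when $k=0$, so assume $k\ge1$. Choose $k+1$ of the coordinates $x_i$ that give an isomorphism $L\to\mathbb P^k$, and call them $u$. Restricting $F$ to $L$ gives a weighted form $F_L\in K[y,u]$ that is monic and cubic in $y$.

If $F_L$ is reducible over $K$, then it has a factor $y-h(u)$, because it is a cubic. In that case $L$ is full.

Suppose that $F_L$ is irreducible over $K$. Let $x\in\Omega(T)\cap L$, and let $y\in K$ be a root of $F(y,x)$. Since $F$ is monic with integral coefficients, we have $y\in\mathcal O$ and $\|y\|\ll_FT^w$. Also $u$ is integral and $\|u\|\ll T$. Proposition 9 gives a form that vanishes on $\Omega(T)\cap L$ but not on $L$, of degree
$$\ll_FT^{\theta(k,3)}(\log T)^{O_F(1)}.$$
The constants in Proposition 9 do not depend on the coefficients of $F_L$, so this bound is uniform in $L$. We have $\theta(k,3)\le\theta(m,3)<\theta$. Hence $\Omega(T)$ is not $T^\theta$-dense in $L$ once $T\ge T_0(K,F,\theta)$.

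This proves (H2), and the case $L=\mathbb P^m$ proves (H1). Proposition 12 now gives the theorem. $\square$

**Proof of Theorem 1.** We use the usual reduction (cf. [Br, Lemma 3]). Let $z$ generate $K(Y)$ over $K(\mathbb P^m)$, with minimal polynomial $z^3+a_1z^2+a_2z+a_3$. Choose a nonzero form $q$ of degree $w\ge1$ such that each $f_i=q^ia_i$ is a form with coefficients in $\mathcal O$. Then $F=y^3+f_1y^2+f_2y+f_3$ satisfies the hypotheses of Theorem 2.

Let $U\subset Y$ be a dense open set on which $z$ is regular and $q\circ f$ does not vanish. If $P\in U(K)$ and $x=f(P)$, then $q(x)z(P)$ is a root of $F(y,x)$. So $f(U(K))\subset\Omega$, and Theorem 2 bounds its contribution by $O_f(B^m)$.

The set $f(Y\setminus U)$ lies in a hypersurface of $\mathbb P^m$. By the trivial bound, it also contributes $O_f(B^m)$ points. $\square$

**Proof of Corollary 4.** Use the trivial bound for proper subvarieties and Theorem 1 for covers of degree $3$. For covers of degree at least $4$, remove a proper closed subset of the base to make the cover quasi-finite. Then (1) is the main theorem of [BCSSV].

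Now let $Y\to\mathbb P^m$ be Galois with group $G$, and work over a dense open set above which it is finite étale. A point with specialized Galois group $G'$ lifts to a $K$-point of $Y/G'$, which is a cover of degree $[G:G']$. Apply the first assertion to the finitely many subgroups of index at least $3$. $\square$
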